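# Exact Shortest Paths in $o(n^{1/3})$ Rounds: A Communication-Avoiding Min-Plus Product

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since 2015, the best classical algorithm for exact weighted all-pairs shortest paths (APSP) in the Congested Clique has used $\tilde O(n^{1/3})$ rounds. We give one that uses $n^{1/3}/2^{\Omega(\sqrt{\log n})}$ rounds. We also compute the min-plus product with asymptotically less communication than the Hong–Kung and Irony–Toledo–Tiskin bounds for conventional matrix multiplication. The algorithm uses a new data-dependent recursion, whose schedule resembles the breadth-first/depth-first scheduling of Communication-Avoiding Parallel Strassen.

## 1. Introduction

The min-plus product of two $n\times n$ matrices is $(A\star B)_{ij}=\min_k(A_{ik}+B_{kj})$. APSP reduces to $\lceil\log_2 n\rceil$ such products by repeated squaring.

A *word* holds $O(\log n)$ bits or one matrix entry. We use two distributed models, with input and output distributed evenly by rows.

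- In the *Congested Clique* there are $n$ nodes, and in each round every node may send one word to every other node.
- In the *distributed-memory model*, $P$ processors communicate in supersteps. The *bandwidth cost* is the sum, over supersteps, of the largest number of words that a processor sends or receives.

### Previous results

**Congested Clique.** Censor-Hillel, Kaski, Korhonen, Lenzen, Paz and Suomela [2] compute the min-plus product in $O(n^{1/3})$ rounds and APSP in $O(n^{1/3}\log n)$ rounds. Faster algorithms exist for small weights and for approximate distances [2, 4, 5]. To my knowledge, no classical $o(n^{1/3})$ bound was known for exact distances with polynomially bounded weights. Izumi and Le Gall [3] call breaking the $\tilde O(n^{1/3})$ barrier "a fundamental challenge in distributed graph algorithms". They obtain $\tilde O(n^{1/4})$ rounds with quantum messages and leave the classical case open.

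**Bandwidth and I/O.** Algorithms that form all $n^3$ sums need $\Omega(n^3/\sqrt M)$ transfers with a fast memory of size $M$ [6]. On $P$ load-balanced processors with memory $M$ each, they need bandwidth $\Omega(n^3/(P\sqrt M)+n^2/P^{2/3})$ [7, 8]. Blocked and 2.5D algorithms attain these bounds, also for APSP [9].

**Sequential time.** Williams [10] obtained time $n^3/2^{\Omega(\sqrt{\log n})}$. Alman and Vassilevska Williams [11] recently obtained truly subcubic time, with improvements in [12]. These operation counts exceed $n^{2.99}$, whereas the algorithm of [2] moves only $O(n^{7/3})$ words in total. Simulating them operation by operation therefore does not help.

Without fast matrix multiplication, Abboud, Fischer, Kelley, Lovett and Meka [13] saved a factor $2^{\Omega((\log n)^{1/7})}$ for the *Boolean* product. This was improved to $2^{\Omega(\sqrt{\log n})}$ in [14]. The authors of [13] asked whether their approach extends to min-plus.

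### New results

All algorithms below are Las Vegas: their output is always correct. They only add, subtract and compare entries, so they also apply to real entries.

**Theorem 1.** In the Congested Clique, the min-plus product can be computed in
$$n^{1/3}/2^{\Omega(\sqrt{\log n})}$$
rounds with high probability. The same holds for exact APSP in directed graphs with polynomially bounded integer weights and no negative cycle.

**Theorem 2.** Let $1\le P\le n$ and $M\ge n^2/P$. On $P$ processors with $O(M)$ words each, the min-plus product can be computed with expected bandwidth cost
$$O\Big(\frac{n^3}{P\sqrt M}+\frac{n^2}{P^{2/3}}\Big)\cdot 2^{-\Omega(\sqrt{\log P})}.$$

**Theorem 3.** Without fast matrix multiplication, the min-plus product can be computed sequentially

(a) in expected time $n^3/2^{\Omega(\sqrt{\log n})}$;

(b) with $n^3/(\sqrt M\,2^{\Omega(\sqrt{\log n})})$ expected word transfers, for fast memory size $n^\sigma\le M\le n^{2-\sigma}$ and any fixed $\sigma>0$.

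**Limitations.** The saving in Theorem 1 exceeds every power of $\log n$, but it is not polynomial. Whether $n^{1/3-\Omega(1)}$ rounds suffice remains open. Theorem 3(a) answers the question of [13] but is not a running-time record. For very small polynomial $M$, the algorithms of [11, 12] beat Theorem 3(b). The constants are far too large for practical use.

### Approach and credit

Ballard, Demmel, Holtz, Lipshitz and Schwartz [1] observed that running a fast algorithm inside each processor does not reduce communication. The recursion itself must be distributed. Their algorithm, CAPS, forms subproblems in place in a common layout. Breadth-first steps hand the subproblems to different processors, and depth-first steps make them fit in memory. Communication falls because the subproblems have smaller total volume than their parent.

Strassen's identity is unavailable over $(\min,+)$, but our recursion also reduces volume. Its subproblems are sparse, and the appropriate volume is the Loomis–Whitney quantity of [7]. We show that every subproblem that is not already cheap contains one of two things:

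- an unusually dense rectangle; or
- a rectangle of outputs on which a single index $k^*$ is at least as good as nearly all candidates.

Either one reduces the volume.

The comparisons use Fredman's trick [18], and the choice of $k^*$ uses a Clarkson–Shor sampling argument [19]. The moment and positivity arguments come from Kelley and Meka [15] and Kelley, Lovett and Meka [16]. Trading density against a small power of rectangle size follows Kelley and Lyu [17]. Peeling dense rectangles follows [13], and the partition into boxes resembles that of [5]. The only outside result used without proof is Lenzen's routing theorem, stated in Section 6.

## 2. Tasks and the decomposition

We may assume that all entries are finite. If $u$ bounds the absolute values of the finite entries, replace $\infty$ by $3u+1$ and read any result above $2u$ as $\infty$.

A **task** $\mathcal T$ consists of nonempty sets $I,K,J\subseteq[n]$ and three **sides**
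$$X\subseteq I\times K,\qquad Y\subseteq K\times J,\qquad W\subseteq I\times J.$$
A **wedge** is a triple $(i,k,j)$ with $(i,k)\in X$ and $(k,j)\in Y$. It is a **triangle** if also $(i,j)\in W$. Let $\mathrm{val}_{\mathcal T}(i,j)$ be the minimum of $A_{ik}+B_{kj}$ over triangles $(i,k,j)$, or $\infty$ if there is none. Put
$$\Phi(\mathcal T)=\sqrt{|X|\,|Y|\,|W|}.$$

The decomposition accesses its data in a restricted way. **Line** $x$ consists of row $x$ and column $x$ of $A$, of $B$, and of the 0/1 matrices of all tasks. It also records which index sets contain $x$. There is a public **table** of $O(n)$ words.

In one **pass**, each line is processed separately with access to the table. The line may be modified, and it contributes $O(1)$ words to the table. Between passes we compute on the table and make random choices. For example, one pass can publish a row or a column, or the degrees of all vertices into a public set.

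**Proposition 4.** There is a constant $C_1\ge1$ with the following property. Let $h\ge1$ be an integer and $N=2^{C_1h^2}$. An algorithm making at most $N$ passes outputs, with probability at least $1/2$, at most $N$ tasks such that
$$A\star B=\min_{\mathcal T}\mathrm{val}_{\mathcal T},\qquad \sum_{\mathcal T}\Phi(\mathcal T)\le 2^{-h/4}n^3+Nn^2 .$$
Otherwise it reports failure.

Sections 3–5 prove this.

### Parameters

Fix the following absolute constants, in order:

- $L=2^{12}$, $\eta=2^{-120}$ and $\Lambda=9L^2$;
- an integer $t$ with $t!\,(\eta/4)^t>\Lambda^{2t}$;
- $Q=(8t^2+1)^{t^2}$ and $c_0=(\eta/4)^t/(2Q)$;
- $\varepsilon\le1/3$, the reciprocal of an integer, with $(2\Lambda^2)^t\sqrt{300\varepsilon}\le c_0/4$.

Given $h$, set
$$p=2h,\qquad q=p/\varepsilon,\qquad \rho=c_02^{-(2t+1)h-4},\qquad \delta=\min\{2^{-(h+1)q},\,2^{-2thp}\}.$$
Let $\gamma=1/(Ch)$, where the integer constant $C$ is large enough that, for all $h\ge1$,
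$$4\gamma q\le1,\qquad 2t\gamma h\le1,\qquad 2^{2\gamma(h+1)}\le1+\varepsilon,\qquad \rho^\gamma\ge\tfrac12. \tag{1}$$
In particular $2\gamma\le\varepsilon$. Both $1/\rho$ and $1/\delta$ are $2^{O(h^2)}$.

### The potential

Let $\alpha,\beta,w$ be the densities of $X,Y,W$ in $I\times K$, $K\times J$, $I\times J$. Put $V=|I||K||J|/n^3$ and
$$\Psi(\mathcal T)=V^{1-\gamma/4}(\alpha\beta w)^{1/4}.$$
Then
$$\Phi(\mathcal T)=n^3\,\Psi(\mathcal T)\,(V^\gamma\alpha\beta w)^{1/4}. \tag{2}$$
Call $\mathcal T$ **finished** if $V^\gamma\alpha\beta w\le2^{-h}$. An unfinished task satisfies
$$\alpha,\beta,w>2^{-h},\qquad V>2^{-h/\gamma},\qquad \Psi(\mathcal T)\ge2^{-O(h^2)}. \tag{3}$$

The algorithm keeps a list of tasks and a set $K^*$ of pivots. It starts with $K^*=\emptyset$ and the complete task on $[n]^3$, which has $\Psi=1$. It maintains the following invariant.

> For every $(i,j)$, the value $(A\star B)_{ij}$ is attained by an index in $K^*$ or by a triangle of a listed task.

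## 3. Two ways to reduce the potential

Fix an unfinished task $\mathcal T$, and write $\Psi=\Psi(\mathcal T)$. Let $G$ be one of its sides, and let $R$ be a nonempty rectangle in the ambient product set of $G$. Write $v(R)$ for the fraction of that set occupied by $R$. The **ratio** $\lambda(R)$ is the density of $G$ in $R$ divided by the density of $G$. Thus $R$ contains the fraction $f=\lambda(R)v(R)$ of the edges of $G$.

A **move** deletes $G\cap R$ from $G$ and adds at most two new tasks, so that

- the invariant is preserved,
- $f\ge2^{-O(h^2)}$, and
- the new tasks have total potential at most $f\Psi/8$.

The deletion multiplies $\Psi$ by $(1-f)^{1/4}\le1-f/4$. By (3), every move therefore lowers the total potential by at least
$$f\Psi/8\ge2^{-O(h^2)}. \tag{4}$$

Call $R$ **heavy** if $\lambda(R)v(R)^\gamma\ge L$.

**Lemma 5.** Given a heavy rectangle, a move can be made in $O(1)$ passes.

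*Proof.* The argument is symmetric in the three sides, so let $R=S\times T$ be heavy in $W$. Consider the three ratios on the box $S\times K\times T$. We first arrange that the ratio of $R$ is the largest of them.

Suppose instead that, say, $X$ has a larger ratio on $S\times K$. Replace $R$ by whichever of $S\times K$ (in $X$) and $S\times J$ (in $W$) has the larger ratio, and use the box $S\times K\times J$. Neither $\lambda$ nor $v$ decreases, so the new rectangle is heavy. Its ratio is the largest on the new box, because $Y$ has ratio $1$ there.

Now add the restriction of $\mathcal T$ to the box as a new task, and delete the edges in $R$ from $\mathcal T$. Every destroyed triangle belongs to the new task. With $\lambda=\lambda(R)$ and $v=v(R)$, the new potential is at most
$$\Psi v^{1-\gamma/4}\lambda^{3/4}=f\Psi(\lambda v^\gamma)^{-1/4}\le f\Psi/8.$$
Finally, $1\le\lambda\le2^h$ and heaviness give $f\ge v\ge2^{-h/\gamma}$. ∎

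Say that $k$ **beats** $k'$ at $(i,j)$ if $A_{ik}+B_{kj}<A_{ik'}+B_{k'j}$. A **pivot rectangle** is a rectangle $R=S\times T\subseteq I\times J$, together with an index $k^*$, such that:

- **(P1)** $v(R)^\gamma\ge1/(2L)$, and $\lambda(R)\ge1/4$ in $W$.
- **(P2)** At most $\eta\alpha\beta|S||K||T|$ wedges $(i,k,j)\in S\times K\times T$ have $k$ beating $k^*$ at $(i,j)$.

Call the wedges counted in (P2) **bad**. Badness is equivalent to
$$A_{ik}-A_{ik^*}<B_{k^*j}-B_{kj}. \tag{5}$$
Once column $k^*$ of $A$ and row $k^*$ of $B$ are public, line $k$ can count its bad wedges by sorting. So (P1) and (P2) can be tested exactly in $O(1)$ passes.

**Lemma 6.** Given a pivot rectangle, a move can be made in $O(1)$ passes.

*Proof.* If $S\times K$ is heavy in $X$, or $K\times T$ is heavy in $Y$, use Lemma 5. Otherwise both ratios are at most $Lv(R)^{-\gamma}\le2L^2$.

Put $a=\sqrt\eta\,\alpha|S|$. For each $k\in K$, sort the edges $(i,k)\in X$ with $i\in S$ by increasing $A_{ik}-A_{ik^*}$, breaking ties by $i$. Put the first $\lfloor a\rfloor$ into a set $X^-$, or all of them if there are fewer.

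If an edge remains, let $\tau_k$ be the value of the first remaining edge. In that case, put into a set $Y^-$ every $(k,j)\in Y$ with $j\in T$ and $\tau_k<B_{k^*j}-B_{kj}$.

By (5), every bad wedge uses an edge of $X^-$ or of $Y^-$. Every edge of $Y^-$ lies in at least $\lfloor a\rfloor+1>a$ bad wedges. Hence
$$|X^-|\le\sqrt\eta\,\alpha|S||K|,\qquad |Y^-|\le\sqrt\eta\,\beta|K||T|.$$

Add $k^*$ to $K^*$ and delete $W\cap R$ from $W$. Add two tasks on $(S,K,T)$, with sides
$$\big(X^-,\ Y\cap(K\times T),\ W\cap R\big)\qquad\text{and}\qquad\big(X\cap(S\times K),\ Y^-,\ W\cap R\big).$$
A destroyed triangle either does not beat $k^*$ or belongs to a new task. So the invariant holds.

Each new task has potential at most
$$\Psi v^{1-\gamma/4}(2L^2\sqrt\eta\,\lambda)^{1/4}\le f\Psi\,(4L^3\sqrt\eta\,\lambda^{-3})^{1/4}\le f\Psi\,(2^8L^3\sqrt\eta)^{1/4}=f\Psi/16.$$
Also $f\ge(2L)^{-1/\gamma}/4=2^{-O(h)}$.

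To carry out the move, line $k$ publishes $\tau_k$ and the row index of the edge that defines it. Every line can then determine its own part of the new tasks. ∎

## 4. Finding a move

**Lemma 7.** For every unfinished task, a procedure making $2^{O(h^2)}$ passes finds a heavy rectangle or a pivot rectangle with probability at least $1/2$.

We first find a rectangle on which $W$ is very regular and $X,Y$ are not too concentrated. Inside it we find the pivot rectangle.

### 4.1 A degree test

Let $G\subseteq U\times U'$, and let $S\subseteq U$ be nonempty. For $y\in U'$, let $d_S(y)$ be the fraction of $S$ adjacent to $y$. A **prefix for $S$** is a nonempty initial segment of $U'$ sorted by decreasing $d_S$. After one pass, the table determines the densities of all rectangles $S\times T$ with $T$ a prefix.

**Lemma 8.** Suppose that, for every prefix $T$, the density of $G$ in $S\times T$ is at most $\theta(|T|/|U'|)^{-2\gamma}$. Then $\mathbb E_y\,d_S(y)^r\le2\theta^r$ for $1\le r\le q$.

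*Proof.* The $s$-th largest value of $d_S$ is at most the average of the $s$ largest, hence at most $\theta(s/|U'|)^{-2\gamma}$. Since $2\gamma r\le1/2$, the $r$-th moment is at most $\theta^r\int_0^1z^{-1/2}\,dz=2\theta^r$. ∎

### 4.2 A regular rectangle

We maintain a rectangle $R_1=I_1\times J_1$ in the side $W$, starting from $I\times J$, with
$$\lambda(R_1)\,v(R_1)^{2\gamma}\ge1. \tag{6}$$
Let $w_1$ be the density of $W$ in $R_1$. By (6), $w_1\ge w$. For $j\in J_1$, let $d_j$ be the fraction of $I_1$ adjacent to $j$ in $W$.

For a tuple $\kappa\in K^l$, let $X_\kappa\subseteq I_1$ and $Y_\kappa\subseteq J_1$ be its common neighbourhoods in $X$ and in $Y$. Put $x_\kappa=|X_\kappa|/|I_1|$ and $y_\kappa=|Y_\kappa|/|J_1|$. Both equal $1$ for the empty tuple.

To **search** a set means to test $\lceil C'h/\delta\rceil$ independent uniform elements of it, where $C'$ is a large constant. The procedure is as follows.

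1. While some $j\in J_1$ has $d_j<(1-2\gamma)w_1$, delete it from $J_1$ and update $w_1$.
2. Search $J_1$ for a column $j'$ whose $W$-neighbourhood $S\subseteq I_1$ has a prefix $T\subseteq J_1$ such that the density of $W$ in $S\times T$ exceeds
$$(1+\varepsilon)\,w_1\,(|S||T|/|R_1|)^{-2\gamma}.$$
If one is found, replace $R_1$ by $S\times T$ and return to step 1.
3. If $R_1$ is heavy, output it.
4. For each $0\le l<2t$, search $K^l$ for a tuple $\kappa$ such that $X_\kappa\times T$ is heavy in $X$ for some prefix $T\subseteq K$. Do the same for $Y$. Output any heavy rectangle found.

Step 2 preserves (6) by construction. For step 1, suppose $R_1$ has $e$ edges and $s$ columns. The left side of (6) is proportional to $e/s^{1-2\gamma}$. A deletion leaves more than
$$e\big(1-(1-2\gamma)/s\big)\ge e(1-1/s)^{1-2\gamma}$$
edges, so (6) is preserved. Step 1 never lowers $w_1$ and never deletes the last column.

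Each replacement in step 2 multiplies $w_1$ by at least $1+\varepsilon\ge2^\varepsilon$. So there are at most $h/\varepsilon$ replacements, $O(h)$ searches and $2^{O(h^2)}$ passes.

If more than a $\delta$ fraction of a set has the property sought, a search misses it with probability at most $e^{-C'h}$. For large $C'$, no such miss occurs with probability at least $3/4$. **For the rest of Section 4, assume that no such miss occurs and that no heavy rectangle was output.**

Step 3 and (6) give the first inequality below, and step 1 gives the second:
$$v(R_1)^\gamma\ge1/L,\qquad d_j\ge(1-\varepsilon)w_1\ge w/2. \tag{7}$$

From now on, $i$, $j$ and $k$ are uniform in $I_1$, $J_1$ and $K$, and norms refer to these probability measures. Define
$$D(i,j)=\frac{1_W(i,j)}{d_j}-1,\qquad Z(j,j')=\mathbb E_i\,D(i,j)D(i,j').$$

**Lemma 9.**

(a) $\mathbb E\,Z^p\le(300\varepsilon)^p$.

(b) For $0\le l\le2t$ and uniform $\kappa\in K^l$, we have $\|x_\kappa\|_p\le(\Lambda\alpha)^l$ and $\|y_\kappa\|_p\le(\Lambda\beta)^l$.

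*Proof.* (a) Let $S\subseteq I_1$ be the neighbourhood of $j'$. Since $\mathbb E_iD(i,j)=0$,
$$1+Z(j,j')=d_S(j)/d_j\in[0,2^{h+1}].$$
Also $|S|/|I_1|=d_{j'}\ge2^{-h-1}$. By step 2 and (1), Lemma 8 applies with $\theta=(1+\varepsilon)^2w_1$ for all but a $\delta$ fraction of the $j'$. Since $(1+\varepsilon)^2/(1-\varepsilon)\le1+5\varepsilon$, we get
$$\mathbb E(1+Z)^q\le2(1+5\varepsilon)^q+\delta2^{(h+1)q}\le3e^{5p}.$$

Every moment of $Z$ is nonnegative, because
$$\mathbb E\,Z^r=\mathbb E_{i_1,\dots,i_r}\Big(\mathbb E_j\prod_{s=1}^rD(i_s,j)\Big)^2. \tag{8}$$
The binomial theorem therefore gives
$$\mathbb E(1+Z)^q\ge\binom qp\mathbb E\,Z^p\ge\varepsilon^{-p}\,\mathbb E\,Z^p.$$
Hence $\mathbb E\,Z^p\le3(e^5\varepsilon)^p\le(300\varepsilon)^p$, using $p\ge2$.

(b) We treat $X$; the proof for $Y$ is the same. Let $\nu_l=\|x_\kappa\|_p$ for $\kappa\in K^l$, so $\nu_0=1$. Fix $l<2t$.

For all but a $\delta$ fraction of $\kappa$, either $X_\kappa$ is empty or none of its prefix rectangles is heavy. In the latter case, by (7), Lemma 8 applies to $S=X_\kappa$ with $\theta=L^2\alpha x_\kappa^{-\gamma}$. Appending $k$ to $\kappa$ gives $x_{\kappa k}=x_\kappa d_S(k)$. So in both cases
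$$\mathbb E_k\,x_{\kappa k}^p\le(2L^2\alpha\,x_\kappa^{1-\gamma})^p.$$
By (1) and (3),
$$x_\kappa^{1-\gamma}\le\alpha^{-l\gamma}\max(x_\kappa,\alpha^l)\le2(x_\kappa+\alpha^l).$$
The exceptional tuples add at most $\delta^{1/p}\le\alpha^{l+1}$ to the norm. By induction,
$$\nu_{l+1}\le4L^2\alpha(\nu_l+\alpha^l)+\alpha^{l+1}\le(\Lambda\alpha)^{l+1}.\qquad∎$$

### 4.3 A pivot rectangle

Let $\mu$ be the uniform probability measure on $R_1$.

**Step 1: the sample size.** Define
$$m_l=(\alpha\beta)^{-l}\,\mathbb E_{\kappa\in K^l}\,x_\kappa y_\kappa .$$
Then $m_0=1$. Cauchy–Schwarz and Lemma 9(b) give $m_t\le\Lambda^{2t}<t!\,(\eta/4)^t$. So there is a least $l\in\{0,\dots,t-1\}$ with
$$m_{l+1}\le(\eta/4)(l+1)\,m_l. \tag{9}$$
By minimality, $m_l\ge(\eta/4)^t$. Fix this $l$, and let $\kappa=(k_1,\dots,k_l)$ be uniform in $K^l$.

**Step 2: cells on which the best sampled index is constant.** Suppose $X_\kappa\times Y_\kappa$ is nonempty. For each pair $a<b$ in $[l]$, the comparison of $k_a$ with $k_b$ at $(i,j)$ is the comparison of
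$$u_i=A_{ik_a}-A_{ik_b}\qquad\text{with}\qquad z_j=B_{k_bj}-B_{k_aj}.$$
Take as splitters the values $u_i$, $i\in X_\kappa$, of ranks $\lceil s|X_\kappa|/(4t^2)\rceil$ for $s=1,\dots,4t^2$. They divide the real line into at most $8t^2+1$ classes: the splitters themselves and the remaining open intervals. Each open interval contains $u_i$ for at most a $1/(4t^2)$ fraction of $i\in X_\kappa$.

Group the elements of $X_\kappa$ by their classes over all pairs $a<b$, and do the same for $Y_\kappa$. This partitions $X_\kappa\times Y_\kappa$ into at most $Q$ rectangles, called **cells**.

A cell is **decided** if no pair $a<b$ has its $u_i$ and $z_j$ in the same open interval. By a union bound, undecided cells cover at most a quarter of $X_\kappa\times Y_\kappa$. On a decided cell all comparisons have constant outcomes. So one member of $\kappa$ is optimal among the members of $\kappa$ throughout the cell. Call it the cell's pivot. If $l=0$, the only cell is $R_1$; it is decided, and we give it an arbitrary pivot.

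**Step 3: many cells satisfy (P2).** For a decided cell $R$, let $b(R)$ be the number of its bad wedges divided by $|R||K|$.

Choose $(i,j)\in R_1$ and $k_1,\dots,k_{l+1}\in K$ independently and uniformly. Consider the event that all $(i,k_s,j)$ are wedges and that $k_{l+1}$ beats each of $k_1,\dots,k_l$. At most one of the $l+1$ positions can beat all the others. By symmetry, the event has probability at most $(\alpha\beta)^{l+1}m_{l+1}/(l+1)$.

The event occurs whenever $(i,j)$ lies in a decided cell and $(i,k_{l+1},j)$ is bad for that cell. By (9),
$$\mathbb E_\kappa\sum_{R\text{ decided}}\mu(R)\,b(R)\le(\eta/4)(\alpha\beta)^{l+1}m_l .$$

Call a cell **good** if it is decided and $b(R)\le\eta\alpha\beta$, which is (P2). All cells together have expected measure $(\alpha\beta)^lm_l$. Undecided cells account for at most a quarter of this. By the last inequality, so do the decided cells that are not good.

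Let $R_\kappa=S_\kappa\times T_\kappa$ be a largest good cell, with $S_\kappa=T_\kappa=\emptyset$ if there is none. Then
$$\mathbb E_\kappa\,\mu(R_\kappa)\ge\frac{(\alpha\beta)^lm_l}{2Q}\ge c_0(\alpha\beta)^l. \tag{10}$$

**Step 4: these cells contain their share of $W$.** Define
$$F(\kappa,j)=\mathbb E_i\,1_{S_\kappa}(i)D(i,j),\qquad \mathcal E=\mathbb E_{\kappa,j}\,1_{T_\kappa}(j)F(\kappa,j).$$
By Hölder's inequality, Lemma 9(b) and $\beta^{-1/p}\le2$,
$$|\mathcal E|\le(\mathbb E\,y_\kappa)^{1-1/p}\,\|F\|_p\le(2\Lambda\beta)^l\,\|F\|_p .$$

Since $p$ is even, we may expand the power. Let $\kappa'$ be an independent copy of $\kappa$. Cauchy–Schwarz, the inclusion $S_\kappa\cap S_{\kappa'}\subseteq X_{\kappa\kappa'}$, identity (8) and Lemma 9 give
$$
\begin{aligned}
\|F\|_p^p&=\mathbb E_{i_1,\dots,i_p}\Big[\mathbb E_\kappa\prod_s1_{S_\kappa}(i_s)\Big]\Big[\mathbb E_j\prod_sD(i_s,j)\Big]\\
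&\le\big(\mathbb E_{\kappa,\kappa'}\,x_{\kappa\kappa'}^p\big)^{1/2}\,(\mathbb E\,Z^p)^{1/2}\\
&\le(\Lambda\alpha)^{lp}(300\varepsilon)^{p/2}.
\end{aligned}
$$
By the choice of $\varepsilon$, it follows that $|\mathcal E|\le c_0(\alpha\beta)^l/4$.

By (7), $1+D\le(2/w)1_W$. Therefore
$$\tfrac2w\,\mathbb E\,\mu(W\cap R_\kappa)\ge\mathbb E\,\mu(R_\kappa)+\mathcal E.$$
Together with (10), this shows that
$$\xi_\kappa=\tfrac2w\,\mu(W\cap R_\kappa)-\tfrac12\,\mu(R_\kappa)$$
has expectation at least $c_0(\alpha\beta)^l/4\ge4\rho/w$. Since $\xi_\kappa\le2/w$, we have $\xi_\kappa\ge2\rho/w$ with probability at least $\rho$.

For such $\kappa$, the density of $W$ in $R_\kappa$ is at least $w/4$, and $\mu(R_\kappa)\ge\rho$. By (1) and (7), $v(R_\kappa)^\gamma\ge\rho^\gamma/L\ge1/(2L)$. So $R_\kappa$ satisfies (P1), and it is a pivot rectangle.

**Step 5: the algorithm.** For every $0\le l<t$, sample $\lceil2/\rho\rceil$ tuples. For each tuple, publish the corresponding columns of $A,X$ and rows of $B,Y$, and form the cells in the table. Test every decided cell for (P1) and (P2).

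This takes $2^{O(h)}$ passes and succeeds with probability at least $1-e^{-2}>3/4$. Together with the event assumed in Section 4.2, this proves Lemma 7. ∎

## 5. Proof of Proposition 4

While some task is unfinished, repeat the procedure of Lemma 7 on it until it succeeds. Then make the move of Lemma 5 or Lemma 6. Every rectangle used has been verified exactly, so the invariant holds for all random choices.

The total potential starts at $1$ and stays nonnegative. By (4) there are at most $2^{O(h^2)}$ moves, and hence at most $2^{O(h^2)}$ tasks and pivots. The expected number of passes is also $2^{O(h^2)}$.

At the end all tasks are finished and their total potential is at most $1$. By (2), their total $\Phi$ is at most $2^{-h/4}n^3$. If $K^*\neq\emptyset$, add the complete task on $([n],K^*,[n])$, which has $\Phi=n^2|K^*|$. The invariant now gives $A\star B=\min_{\mathcal T}\mathrm{val}_{\mathcal T}$.

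Finally, choose $C_1$ large and report failure if $N$ passes do not suffice. By Markov's inequality this happens with probability at most $1/2$. ∎

## 6. Scheduling the recursion

### The breadth-first step

As in CAPS, the subproblems are formed in a common layout and then solved simultaneously. Ours have unequal sizes, so each gets a share of the machine roughly proportional to its $\Phi$.

**Proposition 10.** For $1\le P\le n$, the min-plus product can be computed on $P$ processors with local memory and expected bandwidth cost
$$O(n^2/P^{2/3})\cdot2^{-\Omega(\sqrt{\log P})}.$$

*Proof.* If $P$ is bounded by a constant, gather the input on one processor. Otherwise let $h$ be the largest integer with $N=2^{C_1h^2}\le P^{1/100}$, so that $h=\Theta(\sqrt{\log P})$. Put
$$\Delta=2^{h/4}\le N,\qquad H=\frac{n^2}{(P\Delta)^{2/3}}.$$
Then $H\ge N^2n^2/P\ge n$. We achieve memory and expected bandwidth $O(H)$.

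*Forming the tasks.* Give each processor $O(n/P)$ lines, at a cost of $O(n^2/P)$ words. Every processor keeps a copy of the table, and one processor announces the random choices. A pass takes $O(1)$ supersteps and $O(n)$ words per processor. Repeat Proposition 4 until it succeeds. The expected cost is $O(Nn)$, and the tasks occupy $O(Nn^2/P)$ words per processor.

*Allocating the machine.* For each task and each side $G$, put $e_G=\max(|G|,n^2/N^4)$. If some $e_G$ exceeds $|G|$, then $\sqrt{e_Xe_Ye_W}\le n^3/N^2$. Hence
$$\sum_{\mathcal T}\sqrt{e_Xe_Ye_W}\le n^3/\Delta+Nn^2+n^3/N\le3n^3/\Delta .$$
For each task define positive reals $a,b,c$ by
$$abH=e_X,\qquad bcH=e_Y,\qquad acH=e_W.$$
Each of them is at least $n/(N^4\sqrt H)\ge1$. Moreover,
$$\sum_{\mathcal T}abc=H^{-3/2}\sum_{\mathcal T}\sqrt{e_Xe_Ye_W}\le3P. \tag{11}$$

*Cutting tasks into boxes.* We use a greedy rule. Suppose a sequence carries two nonnegative weights, with totals $O(r\theta)$ and $O(r\theta')$ for some $r\ge1$. Suppose each element weighs at most $\theta$ and $\theta'$ respectively. Close an interval as soon as either weight reaches its threshold. This produces $O(r)$ intervals, with weights at most $2\theta$ and $2\theta'$.

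An index meets at most $n\le H$ edges of a side, so we may apply the rule in three stages.

1. Cut $I$ into $O(a)$ intervals $S$, each meeting $O(bH)$ edges of $X$ and $O(cH)$ edges of $W$.
2. For each $S$, cut $J$ into $O(c)$ intervals $T$, each meeting $O(bH)$ edges of $Y$ and having $|W\cap(S\times T)|=O(H)$.
3. For each $(S,T)$, cut $K$ into $O(b)$ intervals, each with $O(H)$ edges of $X$ from $S$ and $O(H)$ edges of $Y$ to $T$.

This partitions $I\times K\times J$ into $O(abc)$ boxes with $O(H)$ edges each. By (11) there are $O(P)$ boxes in all. Assign $O(1)$ boxes to each processor.

In each stage there are $O(P)$ sequences to cut, over all tasks. Assign $O(1)$ of them to each processor. The owners of the lines compute the weights and send them, at a cost of $O(n)$ words per processor. The $O(P)$ cut points are spread evenly and then broadcast, at a cost of $O(P)$.

*Moving the data.* Spread each side $G$ of each task evenly over all processors, together with its matrix entries. Destinations are found from prefix sums of the local counts. This costs $O(Nn^2/P)$ and leaves $O(e_G/P)$ edges of $G$ on each processor.

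An edge of $X$, $Y$ or $W$ is needed by $O(c)$, $O(a)$ or $O(b)$ boxes respectively. Send every edge to the boxes that need it. Each processor receives $O(H)$ words. By (11), it sends
$$\sum_{\mathcal T}O\Big(\frac{c\,e_X+a\,e_Y+b\,e_W}{P}\Big)=O\Big(\frac HP\sum_{\mathcal T}abc\Big)=O(H)$$
words.

Each box is evaluated locally, giving one partial minimum for each of its $W$-edges. These values retrace the routes of the $W$-edges and are combined by taking minima. The cost is the same. Everything after the formation of the tasks takes $O(1)$ supersteps. ∎

### Proof of Theorem 1

Lenzen [20] shows that if every node is the source and the destination of at most $n$ words, all words can be delivered deterministically in $O(1)$ rounds.

It follows that a superstep with load $rn$, for an integer $r$, takes $O(r)$ rounds. Each sender sorts its words by destination and deals them cyclically into $r$ batches. Each batch then has $O(n)$ words per source and per destination.

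Apply Proposition 10 with $P=n$. With high probability, $O(\log n)$ runs of Proposition 4 suffice. The number of rounds is then
$$O(N\log n+H/n)=O(n^{1/3}2^{-h/6}),\qquad h=\Theta(\sqrt{\log n}).$$
For APSP, square the weight matrix, with zero diagonal, $\lceil\log_2n\rceil$ times. The entries remain polynomially bounded, and the factor $\log n$ is absorbed by the saving. ∎

### Depth-first steps: proof of Theorem 2

If $M\ge n^2/P^{2/3}$, use Proposition 10. Otherwise, as in the limited-memory scheme of [1], we process smaller products in sequence. Put
$$P'=\lfloor P^{3/4}\rfloor,\qquad m=\lceil\sqrt M\,P^{1/4}\rceil .$$
Since $P\le n^2/P\le M<n^2/P^{2/3}$, we have $P'\le m\le n$ and $m^2\ge P$.

Cut the matrices into $m\times m$ blocks, padding if necessary. Spread every block evenly over all $P$ processors. This change of layout, and its reversal for the output, cost $O(n^2/P)$, which is within the claimed bound.

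Form $\lfloor P/P'\rfloor=\Theta(P^{1/4})$ groups of $P'$ processors. In each phase, every group fetches one pair of blocks, multiplies them by Proposition 10, and merges the result into the output. Fetching and merging cost $O(m^2/P')=O(M/P^{1/4})$ words per processor. Since $m^2/P'^{2/3}=O(M)$, a phase uses $O(M)$ memory and $O(M)\,2^{-\Omega(\sqrt{\log P})}$ expected bandwidth.

Waiting for the slowest group does not change this bound. Only the number of runs of Proposition 4 is random, and its maximum over the groups has expectation $O(\log P)$. With $N$ and $H$ taken for the parameters $(m,P')$, these runs cost $O(Nm\log P)=O(H)$.

There are $O((n/m)^3)$ block products, hence $O(n^3/(PM^{3/2}))$ phases. Multiplying by the cost of a phase proves the theorem. ∎

### Proof of Theorem 3

(a) Take the largest $h$ with $N\le n^{1/100}$. Each pass above involves $O(1)$ tasks and only scans and sorts. The threshold tests involving $\gamma=1/(Ch)$ reduce to comparing integers with polylogarithmically many bits. So the decomposition takes expected time $Nn^2\log^{O(1)}n$.

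Evaluate each task by the standard join argument [21]. For each $i$, scan either all of $Y$ or all pairs consisting of an $X$-neighbour and a $W$-neighbour of $i$, whichever is smaller. By Cauchy–Schwarz,
$$\sum_i\min\{|Y|,\ \deg_X(i)\deg_W(i)\}\le\sum_i\sqrt{|Y|\deg_X(i)\deg_W(i)}\le\Phi(\mathcal T).$$
The total evaluation time is $O(Nn^2+2^{-h/4}n^3)$.

(b) Put $P=\lfloor n^{\sigma/2}\rfloor$ and $m=\lceil\sqrt M\,P^{1/3}\rceil$. For large $n$ we have $P\le m\le n$. For each of the $O((n/m)^3)$ block products, simulate Proposition 10 with parameters $(m,P)$, one processor at a time in each superstep.

A processor's state has $O(H)=O(M2^{-h/6})$ words, so it fits in fast memory for large $n$. Forming the tasks takes $O(N)$ supersteps in expectation, each with $O(Nm^2)$ transfers. The remaining $O(1)$ supersteps take $O(PH)$ transfers. Since $N^2m^2\le PH$, the expected total is
$$O\big((n/m)^3PH\big)=O\big(2^{-h/6}\,n^3/\sqrt M\big),\qquad h=\Theta(\sqrt{\sigma\log n}).\qquad∎$$
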